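\documentclass[12pt]{article} \textwidth=6in \oddsidemargin=0in
\usepackage{amsmath,amssymb}
\begin{document}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\Z{\mathbb Z} \def\P{\mathbb P} \def\t{\tau} \def\r{\rho} \def\e{\eta}
\def\iy{\infty} \def\d{\delta} \def\om{\omega} \def\th{\theta} \def\vt{\vartheta}
\def\al{\alpha} \def\la{\lambda} \def\La{\Lambda} \def\ep{\varepsilon}
\def\x{{\bf x}} \def\tQ{\tilde Q} \def\Re{{\rm Re}\,} \def\Im{{\rm Im}\,}
\def\tr{{\rm tr}\,} \def\KA{K_{\rm Ai}} \def\sp{\vspace{2ex}}
\newcommand{\C}[1]{{\cal C}_{#1}} \newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\begin{center}{\bf\boldmath #1}\end{center}}
\newcommand{\sub}[1]{\begin{center}{\it #1}\end{center}}
\newcommand{\st}[1]{\sp\noindent{\bf #1}\ }
\def\qed{\hfill$\Box$\sp}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}{\bf\large Local Limit Theorems for ASEP with\\
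\vspace{.5ex}Two-Sided Bernoulli Initial Condition}\end{center}

\begin{abstract}
We consider the asymmetric simple exclusion process $\e_t$ on $\Z$ with two-sided Bernoulli initial condition. For every pair of densities we obtain (1) a Fredholm determinant formula for the distribution of the total flux, and (2) pointwise asymptotics for the covariance of $\e_t(x)$ and $\e_0(0)$. For equal densities the rescaled covariance converges uniformly to the KPZ scaling function and has a complete expansion in powers of $t^{-1/3}$. In a rarefaction fan we find its leading term and the $t^{-2/3}$ correction. At a shock it is a multiple of a random walk transition probability, with error $O(t^{-3/2})$.
\end{abstract}

\sect{I. Introduction}

The asymmetric simple exclusion process (ASEP) goes back to Spitzer \cite{S} and is the standard lattice model of driven transport in one dimension. Its state at time $t$ is a function $\e_t$ on $\Z$, equal to 1 at occupied sites and 0 at vacant ones. Each particle tries to jump one step to the right at rate $p$ and one step to the left at rate $q=1-p$, and succeeds if the target site is vacant. (See \cite{L} for the construction.) In the {\it two-sided Bernoulli initial condition} the sites are occupied independently, with probability $\r_-$ for $x\le0$ and $\r_+$ for $x>0$. We assume throughout that $0<p<q$ and $0<\r_\pm<1$, and write
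\[\t=p/q,\qquad T=(q-p)\,t.\]

For this initial condition Tracy and Widom \cite{TW} found formulas for the density $\P(\e_t(x)=1)$, the correlation function $\P(\e_t(x)=1,\,\e_0(0)=1)$, and the distribution of the total flux. Each is a double series of multiple integrals. They asked whether these could yield the limit theorems known in the totally asymmetric case (TASEP) \cite{BAC}. Limit theorems for the flux have since been proved by other routes \cite{A,AB,ACH}. In particular Aggarwal \cite{A} found a Fredholm determinant formula for $\r_-<\r_+$, and deduced the Baik--Rains limit law for $\r_-=\r_+$.

Less is known about the correlation function. Run two copies of the process with the same clocks, from initial configurations that differ only at 0. At time $t$ they differ at a single site $X_t$, the position of the {\it second class particle}, and
\[\P(\e_t(x)=1,\,\e_0(0)=1)=\r_-\,\P(\e_t(x)=1)+\r_-(1-\r_-)\,\P(X_t=x).\]
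For equal densities van Beijeren, Kutner and Spohn \cite{BKS} predicted in 1985 that $\P(X_t=x)$ is of order $t^{-2/3}$ near the characteristic. Pr\"ahofer and Spohn \cite{PS} identified the expected profile,
\[f_{\rm KPZ}(w)=\frac14\,\frac{d^2}{dw^2}\int s^2\,dF_w(s),\]
where $F_w$ is the Baik--Rains distribution, normalized as in \cite[Sec.~1.3]{A}. Convergence to this profile was proved in the weak sense, that is, after summing over $x$ against test functions. This is due to Baik, Ferrari and P\'ech\'e \cite{BFP} for TASEP, building on \cite{FS}, and to Landon and Sosoe \cite{LS} for ASEP.

For $\r_-<\r_+$ there is a rarefaction fan and $X_t/t$ converges weakly to a uniform law \cite{FK,FGM}; Bufetov and Dordzhiev \cite{BD} recently found the weak limit for general initial data of this type. For $\r_->\r_+$ there is a shock and $X_t$ satisfies a central limit theorem \cite{FF}. When one relation holds among $\r_\pm$ and $\t$ the shock is exactly a random walk \cite{BeS}. Apart from this special case we know of no earlier asymptotic formula for the individual probabilities $\P(X_t=x)$. We obtain one for every pair of densities. Write $\chi=\r(1-\r)$ and $\chi_\pm=\r_\pm(1-\r_\pm)$.

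\st{Theorem 1.}{\it The following hold as $t\to\iy$.

{\rm(a)} Let $\r_-=\r_+=\r$, and set $\ell=2\chi^{1/3}T^{2/3}$ and $w=(x-(2\r-1)T)/\ell$. There are smooth functions $f_0=f_{\rm KPZ},\,f_1,\,f_2,\ldots$ such that for each $n\ge1$ and all $|x|\le 2t$,
\[\Big|\,\ell\;\P(X_t=x)-\sum_{j<n}T^{-j/3}f_j(w)\Big|\le C_n\,T^{-n/3}\,e^{-c_n|w|^3},\qquad c_n>0.\]

{\rm(b)} Let $\r_-<\r_+$, and let $m_{\rm TW}=-1.771\ldots$ be the mean of the GUE Tracy--Widom distribution $F_{\rm GUE}$. Uniformly for $\r=(1+x/T)/2$ in compact subsets of $(\r_-,\r_+)$,
\[\P(\e_t(x)=1)=\r-\frac{m_{\rm TW}}3\,(1-2\r)\,\chi^{-1/3}\,T^{-2/3}+O(T^{-1}),\]
\[\P(X_t=x)=\frac1{2(\r_+-\r_-)T}\Big(1+\frac{m_{\rm TW}}9\,(1+2\chi)\,\chi^{-4/3}\,T^{-2/3}+O(T^{-1})\Big).\]

{\rm(c)} Let $\r_->\r_+$. Let $W_t$ be the random walk from $0$ that steps right at rate $(q-p)\chi_+/(\r_--\r_+)$ and left at rate $(q-p)\chi_-/(\r_--\r_+)$. Uniformly in $x\in\Z$,
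\[\P(X_t=x)=\P(W_t=x)+O(T^{-3/2}).\]}

In (a) the range $|x|>2t$ has exponentially small probability, since $X_t$ steps in each direction at rate at most 1. In (c) we actually obtain a single integral, formula (\ref{shock}), whose error is smaller than every power of $t$. We do not treat the edges of the fan, or densities that vary with $t$.

Our starting point is Aggarwal's determinant. In Sec.~II we turn it into a formula valid for all densities (Theorem~2), which replaces the double series of \cite{TW} for the flux. In Sec.~III we construct contours. In Sec.~IV we expand the moments of the flux to all orders when $\r_-\le\r_+$. This accuracy allows us to take second differences in $x$, which we do in Sec.~V to prove (a) and (b). Part (c) is proved in Sec.~VI.

The main difficulty is that the available bounds on the determinants are doubly exponential in the tails. We overcome it by combining them with probabilistic tail bounds through Markov's inequality for polynomials. A similar use of that inequality, for random matrices, appears in \cite{CGTV}.

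\sect{II. A Determinant Formula for All Densities}

Let $Q=Q_t(x)$ be the number of particles that start at a site $>0$ and are at a site $\le x$ at time $t$, minus the number that start at a site $\le0$ and are at a site $>x$. Thus $Q_t(0)$ is the total flux of \cite{TW}, and $Q_t(x)-Q_t(x-1)=\e_t(x)$. Also $|Q|$ is at most $|x|$ plus a Poisson variable of mean $t$.

With $\Delta$ the second difference in $x$ and $\av{\cdot}$ the expectation, we have
\be(\r_+-\r_-)\,\P(X_t=x)=\Delta\av{Q_t(x)},\label{mean}\ee
\be2\chi\,\P(X_t=x)=\Delta\,{\rm Var}\,Q_t(x)\qquad\mbox{when }\r_-=\r_+=\r.\label{var}\ee
The first identity \cite{FK,BN} holds because changing the density at site 0 from $\r_-$ to $\r_+$ is the same as translating the initial condition by one step. For the second see \cite{BS} or \cite[Sec.~1.2]{A}.

Write $(z)_\iy=\prod_{j\ge0}(1-\t^jz)$ and $(\t)_j=(1-\t)\cdots(1-\t^j)$, and define
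\[\vt(z)=\sum_{n\in\Z}\t^{n(n-1)/2}z^n,\qquad \phi(y)=\frac1{(-\t^y)_\iy},\qquad
\kappa(z)=\frac{(\t)_\iy^2\,\vt(z)}{(z-1)\,(\t z)_\iy(\t/z)_\iy\,\vt(1)}.\]
The function $\kappa$ has simple poles at the integer powers of $\t$, has residue 1 at $z=1$, and satisfies $\kappa(\t z)=-\kappa(z)$. Two cases of Ramanujan's ${}_1\psi_1$ sum \cite[Sec.~5.2]{GR} are
\be\sum_{y\in\Z}\phi(y)z^y=\frac{(\t)_\iy\vt(z)}{(z)_\iy\vt(1)}\quad(0<|z|<1),\qquad
\sum_{y\in\Z}\frac{(\t z)^y}{1+\t^y}=\kappa(z)\quad(1<|z|<\t^{-1}).\label{ram}\ee
Next set $\th_\pm=\r_\pm/(1-\r_\pm)$, $\om=\th_-/\th_+$, $r(z)=z/(1+z)$, and for $m\in\Z$
\[g(z)=(1+z)^x\,e^{T\,r(z)},\quad g_m(z)=z^{-m}g(z),\quad R(z)=\frac{(z/\th_+)_\iy}{(\th_-/z)_\iy},\quad G=g_m\,R.\]

Call two closed curves $\C1,\C2$, given by $|z|=R_j(\arg z)$, {\it admissible} if
\[\t R_2<R_1<R_2,\qquad R_1(\pi)<1<R_2(\pi).\]
Contours are positively oriented and contour integrals carry the factor $1/2\pi i$. For an admissible pair let $K$ be the operator on $\C2$ with kernel
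\[K(v,v')=\int_{\C1}\frac{G(u)}{G(v)}\;\frac{\kappa(v/u)}{v'-u}\;\frac{du}u.\]
The transform of the flux that we use is
\[\Psi(m)=\sum_{j\ge0}\frac{\om^j}{(\t)_j}\,\av{\phi(Q-m-j)},\]
which converges for every $\om$. In the present notation Theorem 4.8 of \cite{A} says\footnote{In \cite{A} the drift is to the right, the integration variables are $\t u$ and $\t v$, and $\kappa$ appears as a series of reciprocal sines, the Poisson sum of the second series in (\ref{ram}). As a check on the normalization, for small $\th_-$ the term of first order in $\t^{-m}$ gives $\av{\t^Q}=(1-\om/\t)\int_{\C2}G(\t v)\,G(v)^{-1}\,dv/v$ with $m=0$. Both sides solve $\partial_tf(x)=p\,f(x-1)+q\,f(x+1)-f(x)$ with the same initial data.}
\be(\om)_\iy\,\Psi(m)=\det(I-K)\qquad\mbox{if }\ \th_-<R_1(0)<R_2(0)<\th_+.\label{agg}\ee

The transform determines the distribution of $Q$ and its generating function. Indeed, by (\ref{ram}) and Euler's expansion of $1/(\om z)_\iy$,
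\be\sum_mz^{-m}\,\Psi(m)=\frac{(\t)_\iy\,\vt(z)}{(z)_\iy\,(\om z)_\iy\,\vt(1)}\;\av{z^{-Q}},\qquad0<|z|<\min(1,\om^{-1}).\label{gen}\ee
For $0<a<1$ let $N_a$ be an integer-valued random variable, independent of the process, with
\[\av{z^{N_a}}=\frac{(a)_\iy\,(\t)_\iy\,\vt(z)}{(az)_\iy\,(\t z)_\iy\,\vt(1)}.\]
It has exponential tails. Comparing coefficients in (\ref{gen}) gives
\be(\om)_\iy\Psi(m)=\P(Q-N_\om\ge m)\qquad\mbox{if }\om<1,\label{prob1}\ee
\be(\t)_\iy\Psi(m)=\av{(Q-N_\t-m+1)^+}\qquad\mbox{if }\om=1.\label{prob2}\ee

\st{Theorem 2.}{\it Let $\r_\pm\in(0,1)$ be arbitrary. Let $\C1,\C2$ be admissible with $R_2(0)<\min(\th_-,\th_+)$, and let $\C1$ avoid the points $\t^n\th_-$. Let $F$ be the rank one kernel
\[F(v,v')=\frac{\kappa(v/\th_-)}{G(v)\,(v'-\th_-)}.\]
Then
\[(\t)_\iy\,\Psi(m)=g_m(\th_-)\,\big[\det(I-K-F)-\det(I-K)\big].\]}

\noindent{\bf Proof.} Suppose first that $\om<1$. By Andr\'eief's identity the $k$th term of the Fredholm series for $\det(I-K)$ is
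\be\frac{(-1)^k}{k!^2}\int_{\C2^k}\int_{\C1^k}\det\big(\kappa(v_i/u_j)\big)\,\det\Big(\frac1{v_i-u_j}\Big)\prod_j\frac{G(u_j)\,du_j}{u_j}\prod_i\frac{dv_i}{G(v_i)}.\label{series}\ee
Begin with contours as in (\ref{agg}) that cross the positive axis just to the right of $\th_-$, and move $\C1$ across $\th_-$. The residue of $G(u)/u$ there is $c_*=g_m(\th_-)(\om)_\iy/(\t)_\iy$. So the old determinant equals $D_0+c_*D_1$, where with the new contour
\[D_0=\det(I-K),\qquad D_1=\det(I-K-F)-\det(I-K).\]
The $k$th term of $D_1$ is obtained from (\ref{series}) by setting $u_1=\th_-$, omitting $G(u_1)\,du_1/u_1$, and multiplying by $k$.

Now move $\C2$ across $\th_-$. This does not change $D_0$. In $D_1$ the product of the two determinants has a double pole at $v_i=\th_-$, whose leading coefficient is $\th_-$ times the product of the $(i,1)$ minors, while $1/G(v_i)\sim(v_i-\th_-)/(c_*\th_-)$. After one residue is taken no pole at $\th_-$ remains. So the $k$ residues in the $k$th term of $D_1$ add up to $-1/c_*$ times the $(k-1)$st term of $D_0$. Hence $D_0$ cancels, and the old determinant equals $c_*D_1$ with both contours moved. By (\ref{agg}) this is the stated formula.

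Further admissible deformations with $R_2(0)<\th_-$ do not change $D_1$. The pole of $G(u_j)$ at $\t^n\th_-$ is cancelled, because there columns 1 and $j$ of the first determinant are proportional. The pole of $\kappa(v_i/\th_-)$ at $\t^n\th_-$ is cancelled by the zero of $1/G(v_i)$.

With the contours fixed, the right side of the formula is analytic in $\th_+>R_2(0)$. It remains to see that $\Psi(m)$ is analytic too. Define $\Psi_n$ by suppressing all jumps outside $[-n,n]$. It is a polynomial of degree at most $n$ in $\r_+$, with coefficients entire in $\om$. For any initial configuration the suppression changes $Q$ with probability at most $C^n/n!$. So $|\Psi_{n+1}-\Psi_n|\le C^n/\sqrt{n!}$ for $\r_+\in[0,1]$ and bounded complex $\om$. By Bernstein's bound on the growth of polynomials this persists, with a larger $C$, for bounded complex $\r_+$. Thus $\Psi(m)$ is entire in $(\r_+,\om)$.\qed

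\sub{Interchanging the densities}

Let $\P^*$ refer to the process with $\r_-$ and $\r_+$ interchanged. The following is a fluctuation relation of a familiar kind. Its sum over $m$ is the ASEP form of an identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen; see \cite{LS}.

\st{Lemma 1.}{\it $\om^m\,\P(Q=m)=\big(g(\th_-)/g(\th_+)\big)\,\P^*(Q=m)$.}

\sp\noindent{\bf Proof.} Consider the process on $[-n,n]$. Let $\mu_y$ be the product measure with density $\r_-$ at sites $\le y$ and $\r_+$ at sites $>y$. Counting particles shows that along any path
\[\mu_0(\e_0)\,\om^Q=\mu_x(\e_t)\,\Big(\frac{1+\th_-}{1+\th_+}\Big)^x.\]
Reverse the path and interchange $p$ and $q$. The product of the rates of its jumps is unchanged, and the total jump rate in state $\e$ changes by $(q-p)(\e(-n)-\e(n))$. So, apart from the last factor displayed, weighting by $\om^Q$ gives the reversed process started from $\mu_x$ and weighted by $\exp\big((q-p)\int_0^t(\e_s(-n)-\e_s(n))\,ds\big)$.

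This weight is bounded. As $n\to\iy$ it becomes independent of what happens in any fixed interval, so it contributes a factor $c(t)$ that does not depend on $x$ or $m$. The reflection $y\to x+1-y$ turns the reversed process into $\P^*$ and preserves $Q$.

Finally take $x=0$. Then $c(t)=\av{\om^{Q_t(0)}}$, and we have shown that under the weight $\om^{Q_t(0)}$ the configuration $\e_t$ has law $\mu_0$. Therefore
\[c'/c=q(\om-1)\r_+(1-\r_-)+p(\om^{-1}-1)\r_-(1-\r_+)=(q-p)(\r_--\r_+),\]
and $c(t)=e^{T(\r_--\r_+)}$.\qed

\sect{III. Contours}

Fix $0<\r_1\le\r_2<1$ and put $\th_j=\r_j/(1-\r_j)$. Let $h(z)$ be $T^{-1}\log|g_m(z)|$ evaluated at $x=(\r_1+\r_2-1)T$ and $m=\r_1\r_2T$. With $z=e^{y+i\al}$ and $r=r(z)$,
\be\partial_yh=-\Re\big[(r-\r_1)(r-\r_2)\big],\qquad\partial_\al h=\Im\big[(r-\r_1)(r-\r_2)\big].\label{dh}\ee
Since $h$ is even in $\al$ we take $0<\al<\pi$.

The ray $\arg z=\al$ is mapped by $r$ to a circular arc from 0 to 1 in the upper half-plane. In the $r$-plane the set $\partial_yh=0$ is a hyperbola with vertices $\r_1$ and $\r_2$, or a pair of lines if $\r_1=\r_2$. Each of its four half-branches starts inside the circle and leaves it, and a circle meets the conic in at most four points. So the ray crosses the left branch once, at $y=y_1(\al)$, and the right branch once, at $y=y_2(\al)>y_1(\al)$, both times transversally. We obtain three facts.

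(H1) For fixed $\al$, $h$ is strictly increasing in $y$ on $[y_1,y_2]$.

(H2) As $\al$ increases, $h$ strictly decreases from $h(\th_1)$ along $y=y_1(\al)$, and strictly increases from $h(\th_2)$ along $y=y_2(\al)$.

(H3) $y_j(\al)\to0$ as $\al\to\pi$. As $z\to-1$ we have $h\to-\iy$ in the region $y\le y_1$ and $h\to+\iy$ in the region $y\ge y_2$.

\noindent The first two follow from (\ref{dh}). The third holds because $h=\Re r+O(\log|r|)$ for large $r$.

\st{Lemma 2.}{\it Let $\r_1=\r_2=\r$ and $\th=\r/(1-\r)$. For $A$ sufficiently large, and then $\al_0$ sufficiently small, there are curves $\C1^0,\C2^0$ that are admissible except for touching at $\th$, and have the following properties. For $|\al|\le\al_0$ the curve $\C{j}^0$ is $\log|z/\th|=(-1)^jA\al^2$. For $z\ne\th$ on $\C{j}^0$ we have $(-1)^j(h(z)-h(\th))>0$.}

\sp\noindent{\bf Proof.} With $\tilde y=y-\log\th$ we have $h-h(\th)=\chi^2(\tilde y\al^2-\tilde y^3/3)+O(\tilde y^4+\al^4)$. This gives the inequalities for $|\al|\le\al_0$, where the curves lie between $y_1$ and $y_2$.

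By (H1) and (H2) there is a unique $y_*(\al)\in(y_1,y_2)$ at which $h=h(\th)$. It is continuous and tends to 0 as $\al\to\pi$. There is an $\ep>0$ such that for $\al_0\le\al\le\pi$ we have $h<h(\th)$ when $y_*-\ep\le y<y_*$, and $h>h(\th)$ when $y_*<y\le y_*+\ep$. Near $\al=\pi$ this follows from (H1) and (H3), and elsewhere from compactness. Continue the two curves into these two strips, keeping the difference of their $y$-values less than $|\log\t|$.\qed

\sect{IV. Moments of the Flux when $\r_-\le\r_+$}

We treat two cases together. In both we put
\[\d=(\chi^2T)^{-1/3},\quad\ell=\frac2{\chi\d^2},\quad x=(2\r-1)T+\ell w,\quad\mu=\r x+\chi T,\quad s=\d(\mu-m).\]
\begin{itemize}
\item {\it Equal densities.} Here $\r=\r_\pm$ is fixed, the variables are $\x=(w,s)$, and $N=N_\t$.
\item {\it Fan.} Here $w=0$, the variables are $\x=(\r,s)$ with $\r\in(\r_-,\r_+)$, and $N=N_\om$.
\end{itemize}
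Call $(\d,\x)$ a {\it lattice point} if $\d>0$ and $x$ and $m$ are integers. For each $\d$ these $\x$ have mesh $O(\d)$. At lattice points define
\[\tQ=Q-N,\qquad P(\d,\x)=\d\;\P(\tQ=m).\]
Fix a real base point $\x_0$, with $w_0\le2$ for equal densities and $w_0=0$ in the fan, and set $\La=2+|w_0|+|s_0|^{1/2}$. The positive constants $c,\,C$ may depend on $p,\,\r_\pm$ and $\r_0$, and on the orders of any expansions or derivatives involved. They never depend on $w_0$ or $s_0$.

\sub{Approximation by holomorphic functions}

\noindent{\bf Lemma 3.} {\it There are $r_0,\,C_0>0$ with the following property. Let $\cal U$ be the complex polydisc of radius $r_0$ about $\x_0$, and let $L\ge L_0=e^{C_0\La^2}$. Then there is a holomorphic function $P_L$ on $\{|\d|<L^{-4}\}\times\cal U$ such that $|P_L|\le e^L$, and $|P-P_L|\le e^{-L}$ at the lattice points of this set.}

\sp\noindent{\bf Proof.} For equal densities let $H=\d\av{(\tQ-m+1)^+}$, so $P=H(s)-2H(s-\d)+H(s-2\d)$. In the fan let $H=\P(\tQ\ge m)$, so $P=\d\,(H(s)-H(s-\d))$. It suffices to approximate $H$ on the polydisc of radius $2r_0\le1/4$. It is given by Theorem~2 and (\ref{prob2}) in the first case, and by (\ref{agg}) and (\ref{prob1}) in the second.

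Put $\th=\r/(1-\r)$, $z=\th e^{\d Z}$ and $\Phi(Z)=\log(g_m(z)/g_m(\th))$. Then
\[\Phi'(Z)=s+2wS-S^2,\qquad S=\frac{r(\th e^{\d Z})-\r}{\chi\d}.\]
This defines $\Phi$ for complex $\d$ and $\x$, and for $|\d Z|\le1$
\be\Phi(Z)=sZ+wZ^2-Z^3/3+O\big(|\d|\,(|Z|^4+|w||Z|^3)\big).\label{Phi}\ee

Take the curves of Lemma 2. (In the fan take those for $\r_0$ and multiply them by $\th/\th_0$.) Write $\al=\d\beta$ and let $\C{j}$ be $\C{j}^0$ multiplied by $\exp(\d(w_0+(-1)^j-d(\beta)))$. Here $d(\beta)=\max(5-|\beta|,0)$ for equal densities and $d=0$ in the fan. These contours satisfy the hypotheses of Theorem~2 and (\ref{agg}) respectively. For $|\al|\le\al_0$ they are given by
\be Z=w_0+(-1)^j(1+A\d\beta^2)-d(\beta)+i\beta.\label{local}\ee
With $\Phi_0=sw_0+ww_0^2-w_0^3/3$ we claim that
\be(-1)^j\,\Re(\Phi-\Phi_0)\ge c\beta^2-C\La^2\qquad\mbox{on }\C{j}.\label{decay}\ee
We need this at lattice points for all $\beta$, and for complex $(\d,\x)$ when $|\beta|\le L$.

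With $Z'=Z-w_0$ the polynomial in (\ref{Phi}) equals
\[\Phi_0-Z'^3/3+(s+w_0^2)Z'+(w-w_0)(2w_0Z'+Z'^2).\]
The claim is clear for $|\beta|\le5$. Next let $\d\ge0$ and $5\le|\beta|\le\al_0/\d$, and assume $A\al_0\le1/20$. Then $X=1+A\d\beta^2\le|\beta|/4$, and the cubic term contributes at least $0.9X\beta^2=0.9(\beta^2+A\d\beta^4)$ to the left side of (\ref{decay}). The quadratic term is at most $0.3\beta^2$ in absolute value. The real parts of the linear terms are $O(\La^2X+\La|\beta|)$, hence at most $0.1\beta^2+C\La^2$, since $\d\La^2$ is small. The error in (\ref{Phi}) is at most $C_1\d(\beta^4+\La^4)$ with $C_1$ independent of $A$, and we take $A\ge2C_1$. This proves (\ref{decay}) in that range.

For $|\al|\ge\al_0$, at lattice points, $\Re(\Phi-\Phi_0)=T(h(z)-h(\th))+O(\La^3\d^{-2})$. By Lemma~2 and continuity, with $r_0$ small, the left side of (\ref{decay}) is then at least $cT\ge c\beta^2$. Finally, for complex $\d$ and $|\beta|\le L$ the value of $\Phi$ on (\ref{local}) differs from its value at $\d=0$ by $O(|\d|L^4)=O(1)$. The claim follows.

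In the new variables
\be K(v,v')\,dv'=\int e^{\Phi(U)-\Phi(V)}\,\frac{R(u)}{R(v)}\;\d\kappa(e^{\d(V-U)})\;\frac\d{1-e^{\d(U-V')}}\,dU\,dV',\label{scaled}\ee
and for equal densities
\[\d\,g_m(\th)\,F(v,v')\,dv'=e^{-\Phi(V)}\,\frac{\d\kappa(e^{\d V})}{R(v)}\;\frac\d{1-e^{-\d V'}}\,dV'.\]
The factors other than the exponentials of $\Phi$ are bounded. Indeed $|V-U|\ge c$, and for equal densities $|V|\ge c$. Moreover $R$ is holomorphic and nonzero near $\th$; for equal densities $R(z)=-(z/\th)(\t z/\th)_\iy/(\t\th/z)_\iy$.

Since $F$ has rank one, $\det(I-K-\la F)-\det(I-K)$ is linear in $\la$. So we may multiply the second kernel by $e^{\Phi_0}$, at the cost of an overall factor $e^{-\Phi_0}=O(e^{C\La^3})$. By (\ref{decay}) both kernels, as functions of $(\beta,\beta')$, are then bounded by $e^{C\La^2-c\beta^2}$.

Define $H_L$ by restricting all integration variables to $|\beta|\le L$, using (\ref{local}). It is holomorphic in $(\d,\x)$. Hadamard's inequality gives
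\[|H_L|\le\exp(e^{C\La^2}),\qquad|H-H_L|\le\exp(e^{C\La^2}-cL^2),\]
and we take $C_0$ large.\qed

\sub{Tail bounds}

For equal densities we use two results of Landon and Sosoe \cite[Sec.~2]{LS}. With $x_*=\lfloor(2\r-1)T\rfloor$,
\be\P\big(|Q_t(x_*)-\av{Q_t(x_*)}|>\sigma T^{1/3}\big)\le Ce^{-c\sigma^{3/2}},\qquad1\le\sigma\le cT^{2/3},\label{LS1}\ee
\be\P\big(|X_t-x_*|>\sigma T^{2/3}\big)\le Ce^{-c\sigma^3},\qquad1\le\sigma\le cT^{1/3}.\label{LS2}\ee

\noindent{\bf Lemma 4.} {\it In both cases, for small $\d$ and $C(1+w^2)\le\sigma\le c\log\d^{-1}$,
\[\P(\d\,|\tQ-\mu|\ge\sigma)\le Ce^{-c\sigma^{3/2}}.\]
In the fan $\d(\mu-\tQ)$ converges in distribution to $F_{\rm GUE}$.}

\sp\noindent{\bf Proof.} The exponential tails of $N$ allow us to pass between $Q$ and $\tQ$. For equal densities $\av{Q}=\mu$, and $\pm(Q_t(x)-Q_t(x_*))$ is a sum of $O((1+|w|)\d^{-2})$ independent Bernoulli variables. So (\ref{LS1}) and Hoeffding's inequality give the bound.

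In the fan consider first $s>0$. Replace $\th_\mp$ by $\th e^{\mp\d\sqrt s}$. This can only decrease the function $Q_0(\cdot)$, and the coupling by common clocks preserves that order. By Chebyshev's inequality and the sum over $m$ of Lemma~1, applied to the new process,
\[\P(Q\le m)\le e^{\Phi(-\sqrt s)-\Phi(\sqrt s)}\le Ce^{-s^{3/2}}.\]

For the other tail we compare $K$ with the Airy kernel $\KA$ on $L^2(s,\iy)$. After conjugation by $e^{\Phi/2}$, (\ref{scaled}) is a product of two kernels, each bounded by $e^{C\La^2-c(\beta^2+\beta'^2)}$. Each differs from its value at $\d=0$ by at most $\d$ times such a bound. (Use Taylor's theorem when $|\beta|,|\beta'|\le\d^{-1/8}$, and the Gaussian factor otherwise.) Hence $K=K_0+D$, where $K_0$ is the operator for $\d=0$ and $D$ has trace norm $\|D\|_1\le\d e^{C\La^2}$.

In $K_0$ write $(V'-U)^{-1}=\int_0^\iy e^{\la(U-V')}d\la$. This gives $K_0=B_1B_2$, where $B_1,B_2$ have Hilbert--Schmidt norms at most $e^{C\La^2}$ and $B_2B_1=\KA$. Therefore
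\[\det(I-K)=\det(I-D)\,\det(I-\KA-D'),\qquad D'=B_2\,D(I-D)^{-1}B_1.\]
For fixed $s$ this tends to $F_{\rm GUE}(s)$. For $|s|\le c\log\d^{-1}$ we have $\|D\|_1,\|D'\|_1\le1/2$. The inequality $|\det(I-B)|^2\le\exp(-2\,\Re\tr B+\|B\|_2^2)$ and the fact $0\le\KA\le I$ then give
\[\P(\tQ\ge m)=\det(I-K)\le C\exp(-\tfrac12\,\tr\KA).\]
Since $\tr\KA\sim\frac2{3\pi}|s|^{3/2}$ as $s\to-\iy$, the proof is complete.\qed

\sub{Interpolation}

Let ${\cal U}_0$ be the real square of half-width $r_0/4$ about $\x_0$.

\st{Lemma 5.}{\it Suppose $|P|\le\ep$ at the lattice points with $\x\in{\cal U}_0$ and $\d<L_0^{-4}$. Then there are smooth functions $p_j$ on ${\cal U}_0$ such that
\[|\partial^kp_j|\le CL_0^{6j+2k}(\ep+e^{-L_0}),\qquad
\Big|P-\sum_{j<n}\d^jp_j\Big|\le C\d^nL_0^{6n}(\ep+e^{-L_0}).\]
Here $\partial^k$ is any derivative of order $k$, and the second bound holds at the lattice points with $\x\in{\cal U}_0$ and $\d\le L_0^{-4}/4$.}

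\sp\noindent{\bf Proof.} Let $E$ be holomorphic on $\{|\d|<L^{-4}\}\times\cal U$ with $|E|\le2e^L$. Suppose $|E|\le\ep'$ at the lattice points of the real box $[0,L^{-4}/4]\times{\cal U}_0$. We show that on the whole box
\be|\partial_\d^j\partial^kE|\le CL^{6j+2k}(\ep'+e^{-L}).\label{markov}\ee
Rescale the domain to the unit polydisc. The lattice points then have mesh $O(L^{-4})$. On the polydisc of radius $1/2$ the Taylor polynomial $E_0$ of degree $\lceil4L\rceil$ differs from $E$ by at most $e^{-L}$. Let $\|\cdot\|$ be the maximum over the box. By Markov's inequality the first derivatives of $E_0$ are at most $CL^2\|E_0\|$ there. So $\|E_0\|\le\ep'+e^{-L}+CL^{-2}\|E_0\|$, whence $\|E_0\|\le2(\ep'+e^{-L})$. Repeated use of Markov's inequality for $E_0$, and Cauchy's estimate for $E-E_0$, give (\ref{markov}).

Now let $L_i=2^iL_0$, $E^{(0)}=P_{L_0}$, and $E^{(i)}=P_{L_i}-P_{L_{i-1}}$. Put $\ep_0=\ep+e^{-L_0}$ and $\ep_i=e^{-L_{i-1}}$. By Lemma~3 and (\ref{markov}), $|\partial_\d^j\partial^kE^{(i)}|\le CL_i^{6j+2k}\ep_i$ on the box for $L_i$. Define
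\[p_j=\frac1{j!}\sum_{i\ge0}\partial_\d^jE^{(i)}\Big|_{\d=0}.\]
The first bound follows. For the second, let $i_*$ be the largest $i$ with $\d\le L_i^{-4}/4$. Then $P=\sum_{i\le i_*}E^{(i)}+O(\ep_{i_*+1})$, and we apply Taylor's theorem to each term. Since $\d L_i^4>1/4$ for $i>i_*$, all the errors together are at most $C\d^n\sum_iL_i^{6n}\ep_i$.\qed

The $p_j$ for different base points agree on overlaps, because the lattice points become dense as $\d\to0$. Increase $C_0$ so that $\d<L_0^{-4}$ puts $|s|$ below the upper limit in Lemma~4. We may then take $\ep=Ce^{-c|s_0|^{3/2}}$ when $|s_0|\ge C(1+w_0^2)$, and $\ep=1$ otherwise. This decay beats every power of $L_0=e^{C_0\La^2}$. So for every $B$, with $C$ depending on $B$,
\be|\partial^kp_j|\le Ce^{Cw^2-B|s|},\qquad\Big|P-\sum_{j<n}\d^jp_j\Big|\le C\d^ne^{Cw^2-B|s|},\label{exp}\ee
the latter when $w^2+|s|\le c\log\d^{-1}$. Since $P\ge0$ and $\sum_mP=\d$ we have $p_0=p_1=0$, and $p_2$ is the limiting density of $\d(\mu-\tQ)$.

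Assume $-(\log T)^{2/5}\le w\le2$. Multiply the expansion by $s^k/\d$, with $k=1$ or 2, and sum over $m$. The terms with $|s|>\frac c2\log\d^{-1}$ contribute less than any power of $\d$, by Lemma~4, the bound $\av{(\tQ-\mu)^4}=O(T^4)$, and Schwarz's inequality. By (\ref{exp}) and the Euler--Maclaurin formula the sums of $s^kp_j$ may be replaced by integrals, to all orders. Thus for every $n$
\be\av{\d^k(\mu-\tQ)^k}=\sum_{j<n}\d^jM_{k,j}+O(\d^ne^{Cw^2}),\qquad M_{k,j}=\int s^k\,p_{j+2}\,ds.\label{mom}\ee
The $M_{k,j}$ are smooth functions of $w$ (of $\r$ in the fan), and each of their derivatives is $O(e^{Cw^2})$.

\sect{V. Equal Densities and the Rarefaction Fan}

\sub{Proof of Theorem 1(a)}

By \cite[Theorem 1.4]{A}, for fixed $w$ the variable $\d(\mu-Q)$ converges in distribution to $F_{-w}$. So $M_{2,0}(w)$ is the second moment of $F_{-w}$, which is even in $w$, and $M_{2,0}''=4f_{\rm KPZ}$.

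We have $\av{(\mu-\tQ)^2}={\rm Var}\,Q+\av{N^2}$, and the last term does not depend on $x$. Substitute (\ref{mom}) into (\ref{var}). A unit step in $x$ is a step $1/\ell=\chi\d^2/2$ in $w$, and $n$ in (\ref{mom}) is arbitrary. So Taylor's theorem gives
\be\ell\;\P(X_t=x)=\sum_{j<n}\d^jf_j(w)+O(\d^ne^{Cw^2}),\qquad f_0=\frac{M_{2,0}''}{2\chi\d^2\ell}=f_{\rm KPZ},\label{pre}\ee
with $f_j$ smooth and $|f_j|+|f_j'|\le Ce^{Cw^2}$. (We absorb the constant ratio of $\d$ to $T^{-1/3}$ into the $f_j$.)

This holds so far for $-(\log T)^{2/5}\le w\le1$. Interchanging particles and holes and reflecting the lattice preserves the dynamics, and replaces $(\r,w)$ by $(1-\r,-w)$. So (\ref{pre}) holds for $|w|\le(\log T)^{2/5}$, the two sets of coefficients agreeing on $[-1,1]$.

It remains to obtain the decay in $w$. By (\ref{LS2}) and monotonicity in $\sigma$,
\be\ell\;\P(X_t=x)\le C\d^{-2}e^{-c|w|^3},\qquad|x|\le2t.\label{crude}\ee
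We show by induction on $j$ that $|f_j(w)|\le Ce^{-c_j|w|^3}$. Given $w$ with $|w|$ large, choose $t$ so that $\d=e^{-a|w|^3}$, where $a$ is a small constant. Then $|w|+1\le(\log T)^{2/5}$. Let $w'$ be the nearest value that corresponds to an integer $x$. By (\ref{pre}) with $n=j+1$ and (\ref{crude}),
\[\d^j|f_j(w')|\le C\d^{-2}e^{-c|w'|^3}+\sum_{i<j}|f_i(w')|+C\d^{j+1}e^{Cw^2}.\]
For $a$ small enough the last term dominates. Also $|f_j(w)-f_j(w')|\le C\d^2e^{Cw^2}$. So $|f_j(w)|\le Ce^{-a|w|^3/2}$, which completes the induction.

Let $\cal R$ be the remainder after $n$ terms. We now know that $|{\cal R}|\le C\d^{-2}e^{-c'|w|^3}$ for $|x|\le2t$. If $\d^{n+2}\ge e^{-c'|w|^3/2}$ this is the desired bound. Otherwise $|w|=O((\log T)^{1/3})$, and (\ref{pre}) gives $|{\cal R}|\le\d^n(|f_n(w)|+C\d e^{Cw^2})$. This too is the desired bound, since now $\d<e^{-c'|w|^3/(2n+4)}$.\qed

\sub{Proof of Theorem 1(b)}

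Here $\mu=\r^2T$, and $M_{1,0}=m_{\rm TW}$ by Lemma~4. So (\ref{mom}) gives, locally uniformly in $\r$ and with smooth $e_j$,
\[\av{Q_t(x)}=\r^2T-m_{\rm TW}\,\chi^{2/3}\,T^{1/3}+\sum_{j=0}^5e_j(\r)\,T^{-j/3}+O(T^{-2}).\]
A unit step in $x$ is a step $1/(2T)$ in $\r$. The first difference is $\P(\e_t(x)=1)$, and the second difference gives $\P(X_t=x)$ by (\ref{mean}). The stated coefficients come from
\[(\chi^{2/3})'=\tfrac23(1-2\r)\chi^{-1/3},\qquad(\chi^{2/3})''=-\tfrac29(1+2\chi)\chi^{-4/3}.\]
\qed

\sect{VI. The Shock}

Now $\om>1$. Write $a=\th_+$ and $b=\th_-$. In this section $R$, $G$ and $K$ refer to $\P^*$, so $R(z)=(z/b)_\iy/(a/z)_\iy$, and (\ref{agg}) applies to $D(m)=\det(I-K)$. We use Sec.~III with $\r_1=\r_+$ and $\r_2=\r_-$, and set $h_*=h(b)-h(a)>0$. Until the last step we assume
\be|x-(\r_++\r_--1)T|\le2T^{0.6},\qquad|m-\r_+\r_-T|\le T^{0.7}.\label{window}\ee
Then $g_m(a)/g_m(b)=e^{-h_*T+o(T)}$. By Lemma~1, typical values of $Q$ under $\P$ are large deviations under $\P^*$. As in the work of Das and Zhu \cite{DZ} on the step initial condition, these are governed by the trace of $K$. We first remove some larger terms by a difference operator in $m$.

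\sub{Reduction to the trace}

Let $\sf E$ be the shift $m\to m+1$. For a large fixed $n$ put
\[\Pi(z)=(1-z/\om)\prod_{j=0}^n(1-\t^jz),\qquad
\nu(z)=\frac{(1/\om)_\iy\,(\t)_\iy\,\vt(z)}{(\t z/\om)_\iy\,(\t^{n+1}z)_\iy\,\vt(1)}.\]
The Laurent coefficients $\nu_y$ of $\nu$ are positive, and the series converges slightly beyond $|z|=\om$. By (\ref{agg}) and (\ref{gen}), $\Pi({\sf E})D(m)=\sum_y\nu_y\,\P^*(Q=m+y)$. Let $N$ now be an independent variable with $\P(N=y)=\nu_y\,\om^y/\nu(\om)$, and let $\tQ=Q-N$. Lemma~1 gives
\be\P(\tQ=m)=\frac{g_m(b)}{\nu(\om)\,g_m(a)}\;\Pi({\sf E})D(m).\label{tilt}\ee

\noindent{\bf Lemma 6.} {\it For $n$ large enough, $\Pi({\sf E})D=-\Pi({\sf E})\,\tr K+O(e^{-(h_*+c)T})$.}

\sp\noindent{\bf Proof.} Let ${\cal B}_j$ be the curve $y=y_j(|\al|)$, modified in a small neighborhood of $-1$ so that ${\cal B}_1$ leaves $-1$ outside and ${\cal B}_2$ encloses it. We keep them in the regions $y\le y_1$ and $y\ge y_2$ respectively. By (H2) and (H3), $h<h(a)$ on ${\cal B}_1$ except at $a$, and $h>h(b)$ on ${\cal B}_2$ except at $b$.

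If $v\in{\cal B}_2$, $j\ge1$, and $\t^jv$ is on or outside ${\cal B}_1$, then $v$ is not in the modified part. So by (H1) and compactness $h(\t^jv)\le h(v)-2c_0$, for some $c_0\in(0,h_*/2)$.

Take $\C2=e^{-\ep}{\cal B}_2$ with $\ep$ much smaller than $c_0$, and any $\C1$ allowed in (\ref{agg}). For each $v\in\C2$ one of the curves $e^{\ep}{\cal B}_1$ and $e^{2\ep}{\cal B}_1$ stays at distance at least $c\ep$ from all the points $\t^jv$. In the integral defining $K(v,v')$ deform $\C1$ to that curve. We get
\[K=K'+\sum_{j=1}^{j_0}\t^{-jm}K_j,\]
where $K'$ is the new integral and the sum consists of the residues at $u=\t^jv$. The number $j_0$ is fixed, the $K_j$ do not depend on $m$, and
\[|K'|\le Ce^{-(h_*-C\ep)T},\qquad|\t^{-jm}K_j|\le Ce^{-c_0T}.\]

Substitute this into the Fredholm series. By Hadamard's inequality the terms of order greater than $k_0=\lceil h_*/c_0\rceil+1$ are within the stated error. So are the terms of order at least 2 that contain a factor $K'$. What remains, apart from $-\tr K$, is a polynomial in $\t^{-m}$ of degree at most $j_0k_0$. It is annihilated by $\Pi({\sf E})$ when $n\ge j_0k_0$.\qed

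Under the double integral for $\tr K$ the operator $\sf E$ is multiplication by $z=v/u$. So (\ref{tilt}), Lemma~6 and the product formula for $\kappa$ give
\be\P(\tQ=m)=\int\!\!\int\frac{g_m(b)\,G(u)}{g_m(a)\,G(v)}\;\frac{\nu(z)}{\nu(\om)}\;\frac{(\t)_\iy\,(z/\om)_\iy}{(1/\om)_\iy\,(1/z)_\iy}\;\frac{du}u\,\frac{dv}v+O(e^{-cT}).\label{double}\ee
The poles at $z=\t^{-1},\ldots,\t^{-n}$ have disappeared. So for large $n$ we may take the contours to be ${\cal B}_1$ and ${\cal B}_2$, indented to pass to the right of $a$ and to the left of $b$.

\sub{Proof of Theorem 1(c)}

Move the $v$-contour across the pole at $b$. In the residue the pole at $u=a$ is cancelled. By (\ref{dh}), $a$ and $b$ are nondegenerate saddle points of $h$, and near them we may take the contours to be circular arcs centered at 0. Everything outside fixed neighborhoods of $a$ and $b$ contributes $O(e^{-cT})$.

Let $\zeta$ be a smooth cutoff with small support, equal to 1 near 0, and let $\d=T^{-0.6}$ in this section. Factoring $1-z/\om$ out of $(z/\om)_\iy$ in (\ref{double}), we obtain
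\[\P(\tQ=m)=P_1(m)+P_2(m)-P_2(m+1)+O(e^{-cT}),\]
where
\[P_1(m)=\frac1{2\pi}\int\zeta(\al)\,e^{-im\al}\;\frac{g(ae^{i\al})}{g(a)}\;\av{e^{-i\al N}}\,d\al,\]
\[P_2(m)=\frac1{4\pi^2}\int\!\!\int\zeta(\al)\,\zeta(\beta)\,e^{im(\beta-\al)}\,B(\al,\beta)\,d\al\,d\beta,\]
and, with $u=ae^{\d+i\al}$ and $v=be^{\d+i\beta}$,
\[B(\al,\beta)=\frac{g(b)\,g(u)\,R(u)}{g(a)\,g(v)\,R(v)}\;\frac{\nu(z)}{\nu(\om)}\;\frac{(\t)_\iy\,(\t z/\om)_\iy}{(1/\om)_\iy\,(1/z)_\iy}.\]

These integrals make sense for all $m\in\Z$. Put $m_*=\r_+\r_-T$. By (\ref{dh}) and (\ref{window}), on the arcs
\[|g_{m_*}(u)/g_{m_*}(a)|\le Ce^{-cT\al^2},\qquad|g_{m_*}(b)/g_{m_*}(v)|\le Ce^{-cT\beta^2}.\]
Each derivative in $\al$ or $\beta$, of these factors or of $R(u)/R(v)$, costs at most a factor $O(T^{0.6})$. Integration by parts therefore gives $|P_i(m)|\le C_kT^2(T^{0.6}/|m-m_*|)^k$ for every $k$. So sums over the range (\ref{window}) may be extended to all $m$ with error $O(T^{-\iy})$, meaning less than every power of $T^{-1}$.

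By Fourier inversion
\[\sum_mP_1(m)=1,\qquad\sum_mm\,P_1(m)=\r_+x+\chi_+T-\av N,\]
\[\sum_mm\,(P_2(m)-P_2(m+1))=\sum_mP_2(m)=\frac1{2\pi}\int\zeta(\beta)^2B(\beta,\beta)\,d\beta.\]
The first identity shows that $\tQ$ lies in the range (\ref{window}) with probability $1-O(T^{-\iy})$. Since $\av{\tQ^2}=O(T^2)$, the others give
\be\av{Q_t(x)}=\r_+x+\chi_+T+\frac1{2\pi}\int\zeta(\beta)^2B(\beta,\beta)\,d\beta+O(T^{-\iy}).\label{EQ}\ee

On the diagonal $z=\om$. With $\la=\d+i\beta$ we find
\[B(\beta,\beta)=\frac{\xi^x\,e^{T\psi}\;\Xi}{(1-e^\la)(1-e^{-\la})},\]
where
\[\xi=\frac{1-\r_++\r_+e^\la}{1-\r_-+\r_-e^\la},\qquad\psi=\frac{\chi_+(\xi^{-1}-1)+\chi_-(\xi-1)}{\r_--\r_+},\]
\[\Xi=\frac{(\t)_\iy^2\,(e^\la/\om)_\iy\,(e^{-\la}/\om)_\iy}{(1/\om)_\iy^2\,(\t e^\la)_\iy\,(\t e^{-\la})_\iy}.\]
Taking the second difference in $x$ multiplies the integrand by $\xi-2+\xi^{-1}$. This removes the pole at $\la=0$, because
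\[\frac{\xi-2+\xi^{-1}}{(1-e^\la)(1-e^{-\la})}=(\r_--\r_+)\,\frac{d\log\xi}{d\la}.\]
Put $\xi=e^{-ik}$, so that $k=-i(\r_--\r_+)\la+O(\la^2)$, and deform to real $k$. The ends of the contour contribute $O(e^{-cT})$. By (\ref{mean}) and (\ref{EQ}), for a small fixed $k_0>0$,
\be\P(X_t=x)=\frac1{2\pi}\int_{-k_0}^{k_0}e^{-ikx}\,\av{e^{ikW_t}}\;\Xi\;dk+O(T^{-\iy}),\label{shock}\ee
since $e^{T\psi}=\av{e^{ikW_t}}$.

We have proved this for $|x-(\r_++\r_--1)T|\le T^{0.6}$. Insert a smooth cutoff in the integral, which changes it by $O(e^{-cT})$. Its sum over all $x$ is then $\Xi|_{k=0}=1$, and by integration by parts its sum outside that range is $O(T^{-\iy})$. Hence $X_t$ lies outside the range with probability $O(T^{-\iy})$, and (\ref{shock}) holds uniformly for all $x$.

Finally, $\Xi$ is even in $\la$, so $\Xi=1+O(k^2)$, while $|\av{e^{ikW_t}}|\le e^{-cTk^2}$ for $|k|\le\pi$. Replacing $\Xi$ by 1 and $k_0$ by $\pi$ therefore changes (\ref{shock}) by $O(T^{-3/2})$, and the result is $\P(W_t=x)$.\qed

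\noindent{\bf Remark.} If $\om=1/\t$ then $\Xi$ is identically 1. This is the case in which the shock is known to move exactly as the walk $W_t$ \cite{BeS}. For general $\om$ the variance of $W_t$ is $T(\chi_++\chi_-)/(\r_--\r_+)$, in agreement with \cite{FF}.

\end{document}
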